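\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\CProj}{\mathrm{CProj}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{con}{Convention}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[A Yano--Obata theorem for the full c-projective group]{A Yano--Obata theorem for the full automorphism group of an analytic c-projective structure}
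\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the full automorphism group of a real-analytic c-projective structure on a closed K\"ahler manifold preserves a volume form and a connection, unless the structure is the flat one on $\CP^n$. The structure need not come from a metric, and the group may have infinitely many components and elements of positive entropy. We also show that, up to finite covers, the action is an isometric extension of affine actions on a family of complex tori.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definitions and main results.}
Let $(M,J)$ be a connected complex manifold of complex dimension $n\ge2$. Unless stated otherwise, connections on $M$ are torsion-free and satisfy $\nabla J=0$. A curve is \emph{$J$-planar} if its acceleration is a complex multiple of its velocity. Two connections have the same $J$-planar curves if and only if
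\begin{equation}\label{eq:change}
\bar\nabla_XY-\nabla_XY=\Phi(X)Y+\Phi(Y)X-\Phi(JX)JY-\Phi(JY)JX
\end{equation}
for some $1$-form $\Phi$.

\begin{defn}
A \emph{c-projective} (or \emph{$h$-projective}) \emph{structure} is a class $[\nabla]$ of connections related by \eqref{eq:change}. It is \emph{analytic} if it locally contains real-analytic connections. We denote by $\CProj(M)$ the Lie group of biholomorphisms preserving $[\nabla]$. This group is \emph{essential} if it preserves no connection of the class.
\end{defn}

Throughout, ``analytic'' applied to connections, functions or forms means real-analytic. Every complex manifold carries analytic c-projective structures, whereas holomorphic ones are rare.

\begin{exmp}
The \emph{flat $\CP^n$} is $\CP^n$ with the class of the Fubini--Study connection. Its group $PGL(n+1,\C)$ is essential, since it contains nontrivial elements whose differential at a fixed point is the identity.
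\end{exmp}

Our main result says that on closed K\"ahler manifolds there is no other example.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected complex manifold of dimension $n\ge 2$ which admits a K\"ahler metric, and let $[\nabla]$ be an analytic c-projective structure on $M$. Then either $(M,[\nabla])$ is the flat $\CP^n$, or the whole group $\CProj(M)$ preserves a smooth volume form and a connection in $[\nabla]$.
\end{thm}

The K\"ahler metric is not assumed to be related to $[\nabla]$ in any way. Unlike in Riemannian conformal geometry, the reason for the theorem is not that the group is compact.

\begin{exmp}\label{ex:torus}
Let $E$ be an elliptic curve and $Z$ any closed K\"ahler manifold. The product of the flat connection on $E^2$ with an analytic connection on $Z$ is invariant under $SL(2,\Z)$, which contains elements of positive entropy. This example can be twisted. For $E=\C/\Z[i]$, take a hermitian line bundle $\mathcal{L}\to E^2$ whose curvature corresponds to a multiple of the invariant indefinite hermitian form $i(z_1\bar z_2-z_2\bar z_1)$. After composition with a translation, every element of $SL(2,\Z)$ lifts to $\mathcal L$ preserving metric and connection. It then preserves an analytic indefinite metric on $\mathbb{P}(\mathcal{L}\oplus\mathcal O)$, and hence a c-projective structure, see Remark~\ref{rem:any}.
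\end{exmp}

\begin{exmp}\label{ex:shear}
Let $s:\Sigma\to A$ be a holomorphic immersion of a closed Riemann surface into a complex torus, and let $f(w,z)=(w+s(z),z)$ on $A\times \Sigma$. Consider connections whose only nonzero holomorphic Christoffel symbols are $\Gamma^z_{zz}=\gamma$ and $\Gamma^a_{bz}=\Gamma^a_{zb}=\theta^a_b$, independent of $w$. Such a connection is $f$-invariant if $s''+2\theta s'=\gamma s'$. Since $s'\neq0$, this has an analytic solution $\theta$ for every analytic connection $\gamma$ on $\Sigma$. The differentials of the iterates of $f$ grow linearly.
\end{exmp}

The second result shows that tori are always responsible for non-compactness, as they are in these examples.

\begin{thm}\label{thm:structure}
Let $(M,[\nabla])$ be as in Theorem~\ref{thm:main}, and not the flat $\CP^n$. Then there are a finite unramified cover $M'\to M$, a subgroup $\Gamma\subset\CProj(M')$ of finite index, a dense Zariski open set $M^0\subset M'$ and a proper holomorphic submersion $p:M^0\to S$ with connected fibres, such that the following holds.
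\begin{enumerate}
\item $\Gamma$ preserves every fibre $X$ of $p$, and so acts by affine maps on its Albanese torus $A$.
\item Let $A_1\subset A$ be the subtorus generated by the images of $f_*-\Id$, $f\in\Gamma$. Every constant vector field tangent to $A_1$ is, near every point of $X$, the projection of a local c-projective vector field of $M'$ tangent to $X$.
\item A general fibre $X$ carries a Riemannian metric for which every $f\in\Gamma$ maps the general fibres of the Albanese map $X\to A$ isometrically onto one another.
\item If $A$ is a point, then $\CProj(M)$ is compact.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:dense}
Let $(M,[\nabla])$ be as in Theorem~\ref{thm:structure}. If $\CProj(M)$ has a Zariski dense orbit, then the Albanese map of $M'$ is a surjective submersion, and $\Gamma$ acts isometrically between its fibres. If $\CProj(M)$ contains an Anosov diffeomorphism, then $M'$ is a torus.
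\end{cor}

\begin{rem}\label{rem:any}
Take an arbitrary analytic affine connection on $M$, possibly with torsion and with $\nabla J\ne0$. Its symmetrized holomorphic Christoffel symbols define a connection in our sense, and this construction commutes with biholomorphisms. So our results apply to all groups of biholomorphisms which preserve an analytic affine connection or an analytic pseudo-Riemannian metric.
\end{rem}

\begin{rem}
The K\"ahler assumption cannot be dropped. On $\C^3\setminus\{0\}$, the holomorphic connection with the single nonzero symbol $\Gamma^1_{22}=z_3$ has nonzero curvature and zero Ricci tensor, so it is not c-projectively flat. It descends to the Hopf manifold defined by $\mathrm{diag}(\frac18,\frac12,\frac12)$. The flow $\mathrm{diag}(e^t,1,e^t)$ preserves it, but preserves no volume form. This is a variant of the construction in \cite{Frances}.

Analyticity is used in an essential way, through Lemma~\ref{lem:gromov} and the continuation of local c-projective vector fields. We do not know whether the theorems hold for $C^\infty$ structures.
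\end{rem}

\subsection{History and motivation.}
The model for statements of this kind is the Lichnerowicz conjecture: the round sphere is the only closed Riemannian manifold with an essential conformal group. Obata \cite{Obata} proved it for connected groups and Ferrand \cite{Ferrand} for the full group. D'Ambra and Gromov \cite{DG} suggested that, more generally, closed manifolds with a rigid geometric structure and a large automorphism group should be almost classifiable; see \cite{MelnickSurvey} for a survey. Essentiality alone does not force flatness. There are closed counterexamples in pseudo-Riemannian conformal geometry \cite{Frances}, in CR geometry \cite{CCM} and in many other parabolic geometries of higher rank \cite{Erickson}. Several of the principal positive results, such as \cite{DAmbra,FM}, concern analytic structures.

The c-projective version is the Yano--Obata conjecture. Matveev and Rosemann \cite{MR}, building on \cite{FKMR}, proved that on a closed K\"ahler manifold other than $\CP^n$ with a Fubini--Study metric, the identity component of the c-projective group of the Levi-Civita connection consists of isometries. This was extended to closed manifolds of arbitrary signature in \cite{BMR} and to complete manifolds in \cite{CEMN}, with affine transformations in place of isometries. Matveev and Neusser \cite{MN} treated the full group of a complete K\"ahler metric. These results hold in the smooth category. They rest on the action of the group on the space of metrics compatible with $[\nabla]$, and a general c-projective structure has no such metric. For general structures, Melnick and Neusser \cite{MeNe} proved flatness near a zero of higher order of a c-projective vector field.

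Theorems~\ref{thm:main} and~\ref{thm:structure} need neither a metric, nor a vector field, nor a fixed point. Their main content concerns transformations which act with infinite order on cohomology. They can therefore also be read as rigidity statements in holomorphic dynamics. Earlier results of this type assume holomorphic geometric structures \cite{Dumitrescu}, or Anosov diffeomorphisms whose invariant foliations are regular or of low dimension \cite{BL,Ghys,Cantat}. Ghys \cite{Ghys} asked whether all holomorphic Anosov diffeomorphisms are algebraic. Corollary~\ref{cor:dense} confirms this on K\"ahler manifolds when an analytic connection is preserved, with no assumption on the foliations.

\section{The Cartan connection and the scheme of the proof of Theorem~\ref{thm:main}}

\subsection{The Cartan connection.}
We recall standard facts from \cite{CEMN,CS}. Let $\fg=\mathfrak{sl}(n+1,\C)$, and let $P\subset PGL(n+1,\C)$ be the stabilizer of a point of $\CP^n$. An analytic c-projective structure determines an analytic principal $P$-bundle $\cG\to M$ with a Cartan connection $\vartheta\in\Omega^1(\cG,\fg)$. Local c-projective transformations and vector fields lift uniquely to symmetries of $(\cG,\vartheta)$, and are determined by the value of the lift at one point.

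The adjoint tractor bundle $\cA=\cG\times_P\fg$ is a bundle of complex Lie algebras. It has a connection $D$ preserving the bracket, with curvature $\ad\,\kappa$, where $\kappa$ is an $\cA$-valued $2$-form. The structure is locally isomorphic to the flat $\CP^n$ if and only if $\kappa=0$. A choice of $\nabla$ in the class gives
$$\cA=TM\oplus\mathfrak{gl}_\C(TM)\oplus T^*M,\qquad D_\xi=\nabla_\xi+\ad\,\xi+\ad\,\mathsf P(\xi),$$
where $\mathsf P(\xi)\in T^*M$. Let $\mathrm{pr}:\cA\to TM$ be the canonical projection. The term $\ad\,\xi$ is complex linear in $\xi$, and $\ad\,\mathsf P(\xi)$ takes values in the kernel of $\mathrm{pr}$. Hence
\begin{equation}\label{eq:dbar}
\mathrm{pr}\circ D^{0,1}=\bar\partial\circ\mathrm{pr}.
\end{equation}

By analyticity, local c-projective vector fields extend to the universal cover $\tilde M$ \cite{Amores}. They form a finite-dimensional real Lie algebra $\fk$. The deck transformations act on it by a representation
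$$\rho:\pi_1(M)\to GL(\fk).$$

\subsection{Orbits of local symmetries.}
A \emph{decoration} on a connected open subset $W$ of $M$, or of a cover of $M$, consists of a real algebraic group $\bB\subset GL(V)$, an analytic map $q:W\to\R^k$ and an analytic $V$-valued differential form $\eta$. A \emph{symmetry} is a pair $(g,B)$, where $g$ is a local c-projective transformation, $B\in\bB$, $q\circ g=q$ and $g^*\eta=B\eta$. Symmetries act on $W$ and on $\cP=\cG|_W\times\bB$. By \emph{orbits} we mean the orbits of the local flows of infinitesimal symmetries.

The following lemma is due to Gromov \cite[\S3]{Gromov}; see \cite{Melnick,Pecastaing} for Cartan geometries. We recall the argument, since we need this particular form.

\begin{lem}\label{lem:gromov}
\begin{enumerate}
\item The germs of symmetries fixing a point of $W$ form a real algebraic subgroup of $P\times\bB$.
\item Let $Z\subset W$ be a nonempty compact union of orbits. Then $Z$ contains an orbit which is a compact submanifold. Moreover, every group of symmetries preserving $Z$ has a subgroup of finite index which preserves an orbit in $\cP|_Z$.
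\end{enumerate}
\end{lem}

\begin{proof}
The form $\vartheta$ and the Maurer--Cartan form of $\bB$ give an analytic parallelism on $\cP$, and $(q,\eta)$ is an equivariant function on $\cP$. Let $K_r$ be the collection of derivatives of order at most $r$ of this function and of the structure functions. It is an equivariant map to an algebraic representation of $P\times\bB$. By the equivalence theorem for analytic parallelisms, two points of $\cP$ are related by a symmetry if and only if all $K_r$ agree at them. This proves (1).

Likewise, a tangent vector is the value of an infinitesimal symmetry if and only if all $dK_r$ annihilate it. Infinitesimal symmetries can be continued along paths, so the orbits foliate $\cP$. By the Noetherian property of analytic functions on compact sets, there is an $r$ such that $\ker dK_r$ is the tangent distribution of this foliation over a neighborhood of $Z$.

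Choose $w\in K_r(\cP|_Z)$ whose $(P\times\bB)$-orbit has minimal dimension. This orbit is closed in $K_r(\cP|_Z)$. So $K_r^{-1}(w)\cap\cP|_Z$ is a principal bundle over a compact subset of $Z$. Its structure group is algebraic and has finitely many components. Its total space is a union of orbits, each of which is open in it. Hence there are finitely many of them, and each projects onto a compact orbit in $Z$. A group of symmetries preserving $Z$ permutes them.
\end{proof}

We call a one-parameter subgroup of a real algebraic group \emph{split} if it is unipotent, or of the form $t\mapsto\chi(e^t)$ for an algebraic homomorphism $\chi$ defined on $\R^*$. We use two facts about Lie groups.
\begin{itemize}
\item[(F1)] Let $G$ have finite index in a real algebraic group, and let $R$ be generated by its split one-parameter subgroups. Then $G=KR$ for every maximal compact subgroup $K$. This follows from the Levi and Iwasawa decompositions.
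\item[(F2)] Let a connected Lie group act transitively on a compact manifold, with stabilizers having finitely many components. Then its maximal compact subgroups act transitively \cite{Montgomery}.
\end{itemize}

\subsection{Scheme of the proof.}
In Section~\ref{sec:curves} we show that a rational curve on which a c-projective flow acts non-compactly forces $M$ to be the flat $\CP^n$. This is the only place where the particular type of the geometry matters.

In Section~\ref{sec:group} we turn discrete symmetries into continuous ones. The Shafarevich map of $\rho$ gives an invariant fibration along whose fibres $\rho$ is abelian. The c-projective vector fields which are tangent to the fibres and affine on their Albanese tori turn out to be complete on a cover $\hat M$. They generate a Lie group $L$, which contains lifts of a subgroup of finite index in $\CProj(M)$.

In Section~\ref{sec:translations} we use Hodge theory to show that the subgroup $N\subset L$ acting by constant translations is compact modulo deck transformations. In Section~\ref{sec:final} we average a volume form, first over $N$ and then over a maximal compact subgroup of $L/N$. Both averages are taken on the whole of $\hat M$. The result is therefore smooth across the singular fibres, and its invariance need only be checked at generic points.

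\section{Invariant rational curves}\label{sec:curves}

In this section $\hat M$ is any connected cover of $M$. For holomorphic Cartan connections it is well known that tractor bundles are trivial along rational curves, see \cite{BiswasMcKay}. In the next lemma an invariant flow replaces holomorphy.

\begin{lem}\label{lem:curve}
Let $u:\CP^1\to\hat M$ be holomorphic and nonconstant. Let $\varphi_t$ be the flow of a c-projective vector field, and suppose that $\varphi_t\circ u=u\circ m_t$, where $m_t(z)=z+t$ or $m_t(z)=e^tz$. Then $u^*T\hat M$ is ample, and $\kappa$ vanishes at every point of $u(\CP^1)$.
\end{lem}

\begin{proof}
If a loop $c$ in $\CP^1$ avoids the fixed points of $m_t$, then the length of $m_t\circ c$ tends to $0$ as $t\to\infty$. The holonomies of $u^*D$ along $c$ and along $m_t\circ c$ are conjugate, so the holonomy along $c$ is unipotent. By continuity this holds for all loops. By Kolchin's theorem, $u^*\cA$ has a filtration by parallel subbundles whose successive quotients have trivial holonomy. Since $H^1(\CP^1,\mathcal O)=0$, the holomorphic bundle $(u^*\cA,D^{0,1})$ is trivial. Its bracket is holomorphic and hence constant, so $u^*\cA\cong\CP^1\times\fg$.

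By \eqref{eq:dbar}, the kernel of $\mathrm{pr}$ is a holomorphic family of parabolic subalgebras. It defines a holomorphic map $\psi:\CP^1\to\CP^n$ with $u^*T\hat M\cong\psi^*T\CP^n$. The map $\psi$ is not constant, because $du$ is a nonzero homomorphism from $\mathcal O(2)$ to this bundle. So $u^*T\hat M$ is ample.

The flow preserves the Harder--Narasimhan filtration of $u^*T\hat M$. Its quotients have the form $E_j\otimes\mathcal O(j)$, with vector spaces $E_j$ and $j\ge1$. On each of them, and on the trivial bundle $u^*\cA$, the flow is the product of a linear flow with the standard lift of $m_t$. We view $\kappa$ as an invariant section of $u^*(T^*\hat M\otimes T^*\hat M\otimes\cA)$ and decompose it by type. If it is nonzero, it induces a nonzero continuous invariant section $\sigma$ of some quotient of the induced filtration. Such a quotient is $E\otimes\mathcal O(-j)\otimes\mathcal O(-k)$ with $j,k\geq1$, where either line bundle may be replaced by its conjugate. For the standard metrics and a suitable endomorphism $\Theta$ of $E$, invariance gives
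$$|\sigma(m_tz)|=|dm_t(z)|^{-(j+k)/2}\,|e^{t\Theta}\sigma(z)|.$$
If $z$ is not fixed, then $|dm_t(z)|\to0$ as $t\to\pm\infty$. Since $\sigma$ is bounded, $e^{t\Theta}\sigma(z)\to0$ in both directions. This forces $\sigma(z)=0$, a contradiction.
\end{proof}

A zero $x$ of a c-projective vector field $Y$ is called \emph{split} if $\vartheta_b(Y)$, for $b\in\cG_x$, generates a split one-parameter subgroup of $P$.

\begin{prop}\label{prop:split}
Suppose that $M$ is not the flat $\CP^n$. Let $F\subset\hat M$ be a compact connected complex submanifold. If a c-projective vector field $Y$ on $\hat M$ is tangent to $F$ and has a split zero $x\in F$, then $Y$ vanishes on $F$.
\end{prop}

\begin{proof}
The Cartan exponential map at $b$, followed by the projection to $\hat M$, is a submersion near $0\in\fg$. It intertwines the linear flow generated by $\ad\,\vartheta_b(Y)$ with the flow of $Y$. So on jets of functions at $x$ the flow is unipotent, or diagonalizable with integer weights.

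By \cite{Fujiki,Lieberman}, the connected group of biholomorphisms of the compact K\"ahler manifold $F$ fixing $x$ is linear algebraic and acts meromorphically on $F$. Its representation on jets of high order at $x$ is algebraic and faithful. Hence $Y|_F$ generates an algebraic action of $\C$ or $\C^*$. Every point of $F$ where $Y\ne0$ therefore lies on a curve as in Lemma~\ref{lem:curve}.

Suppose that there is such a point. Then $M$ contains a rational curve along which $TM$ is ample. So $M$ is rationally connected, and hence simply connected \cite{Campana91}. Thus $\hat M=M$, and we may repeat the argument with $F=M$. By Lemma~\ref{lem:curve}, $\kappa$ vanishes on the dense set where $Y\ne0$. The developing map $M\to\CP^n$ is then a covering, and so an isomorphism. This was excluded.
\end{proof}

\section{The c-projective group virtually lifts to a connected group}\label{sec:group}

Since $\pi_1(M)$ has finitely many subgroups of each index, a subgroup of finite index in $\CProj(M)$ lifts to any given finite cover. A volume form on the cover can be summed over the sheets. A volume form invariant under a subgroup of finite index can be summed over the cosets. Finally, $\CP^n$ covers no other complex manifold, as each of its biholomorphisms has a fixed point. So in the proof of Theorem~\ref{thm:main} we may pass to finite covers and to subgroups of finite index.

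\subsection{An invariant fibration.}
We use the following results on a closed K\"ahler manifold $M$.
\begin{itemize}
\item[(S1)] For every normal subgroup $\Delta\subset\pi_1(M)$ there is a meromorphic fibration of $M$, the \emph{$\Delta$-reduction}, which is holomorphic and proper on a dense Zariski open set. Its fibre through a very general point is the largest irreducible subvariety through that point whose normalization has a fundamental group with finite image in $\pi_1(M)/\Delta$ \cite{Campana94,Kollar}.
\item[(S2)] Let $\rho$ be a linear representation of $\pi_1(M)$ over $\C$. After replacing $M$ by a finite unramified cover, the base of the $(\ker\rho)$-reduction is bimeromorphic to the total space $T$ of a smooth fibration in complex tori over a variety of general type \cite[Th\'eor\`eme 6.5]{CCE}.
\end{itemize}

A linear group is \emph{neat} if the eigenvalues of each of its elements generate a torsion-free group. A neat group is torsion-free and has connected Zariski closure. Every finitely generated linear group has a neat subgroup of finite index \cite[Theorem 6.11]{Raghunathan}.

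\begin{prop}\label{prop:fibration}
After replacing $M$ by a finite cover, the group $\Pi=\rho(\pi_1(M))$ is neat, and there are a subgroup $\Gamma\subset\CProj(M)$ of finite index, a dense Zariski open set $M^0$ and a proper holomorphic submersion $p:M^0\to S$ with connected fibres, with the following properties. Every fibre $X$ is $\Gamma$-invariant, and $\Lambda=\rho(\pi_1(X))$ is a torsion-free abelian normal subgroup of $\Pi$.
\end{prop}

\begin{proof}
First make $\Pi$ neat, and then apply (S2). The representation $\rho$ factors through $\pi_1(T)$. Indeed, it has finite, hence trivial, image on the general fibre of the reduction. Small loops around the discriminant have images of finite order, which are also trivial. So the torus fibres of $T$ define an abelian normal subgroup $\Lambda_0\subset\Pi$.

Lifts of c-projective transformations act on $\fk$, so $\CProj(M)$ preserves $\ker\rho$ and acts bimeromorphically on $T$. It preserves the torus fibration, because a variety of general type is not swept out by nonconstant images of tori. The bimeromorphic group of the base is finite. Let $\Gamma$ be the kernel of the action on the base.

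Let $p$ be the $\rho^{-1}(\Lambda_0)$-reduction, restricted to a set where it is a proper submersion. It is $\Gamma$-equivariant. Its general fibre contains the preimage of a general torus, and is therefore preserved by $\Gamma$. By continuity all fibres are preserved. The group $\Lambda$ is virtually abelian and neat, and hence abelian and torsion-free. It is normal because the image of $\pi_1(X)$ is normal in $\pi_1(M^0)$, which surjects onto $\pi_1(M)$.
\end{proof}

\begin{con}
From now on $M$ is not the flat $\CP^n$, and $M$, $\Gamma$, $p$ are as in Proposition~\ref{prop:fibration}. We put $\hat M=\tilde M/\ker\rho$. The deck group of $\hat M\to M$ is $\Pi$. The fields of $\fk$ are defined on $\hat M$, and the elements of $\Gamma$ lift to $\hat M$. The preimage $\hat M^0$ of $M^0$ is connected.
\end{con}

\subsection{Vector fields which are affine on the Albanese tori.}
The spaces $V=H_1(X,\R)$ form a local system on $S$. Every class in $H^1(X,\R)$ is represented by the real part of a unique holomorphic $1$-form. Evaluation of these forms on tangent vectors gives an analytic $V$-valued $1$-form $\alpha$ along the fibres of $p$. It is the differential of the Albanese map. Let $\bB\subset SL(V)$ be the algebraic group of elements commuting with the monodromy of the local system. For $f\in\Gamma$ we have $f^*\alpha=f_*\alpha$ and $f_*\in\bB$. Put
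$$\fl=\{Y\in\fk:\ dp(Y)=0\ \text{ and }\ \mathcal L_Y\alpha=B_Y\alpha\ \text{ on }\hat M^0,\ \text{ for some }B_Y\in\mathrm{Lie}\,\bB\}.$$
Here $B_Y$ is unique, since the values of $\alpha$ on any open subset of a fibre span $V$. Let $\fn\subset\fl$ consist of the fields for which $\alpha(Y)$ is a locally constant section of the local system. Let $\fh\subset\fn$ consist of those with $\alpha(Y)=0$. All three Lie algebras are $\Pi$-invariant.

We describe them over a small ball in $S$. Let $W$ be its preimage under $p$, and $\hat W$ a component of the preimage of $W$ in $\hat M$. Then $\hat W\to W$ has deck group $\Lambda$, and $\Lambda$ is the quotient of the lattice $H_1(X,\Z)/\text{torsion}$ by a sublattice $\Lambda'$. Integrating $\alpha$ along the fibres, starting from a holomorphic section, we obtain an analytic map $a:\hat W\to V/\Lambda'$. It satisfies $a\circ\lambda=a+\lambda$ for $\lambda\in\Lambda$, and $(p,a)$ is proper. By Cartan's formula, every $Y\in\fl$ satisfies
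\begin{equation}\label{eq:affine}
\alpha(Y)=B_Y\,a+\tau_Y\circ p,\qquad B_Y\Lambda'=0,
\end{equation}
for some $V$-valued function $\tau_Y$. In particular, $\alpha(\lambda^*Y-Y)=B_Y\lambda$ is constant. Therefore
\begin{equation}\label{eq:U}
U:=\sum_{Y\in\fl}B_Y(V)\ \subset\ \alpha(\fn).
\end{equation}

Lemma~\ref{lem:gromov} applies to each of the three algebras. Indeed, let $\nu$ be an analytic volume form on the ball. By analytic continuation, $\fl$ is the algebra of germs of infinitesimal symmetries of the decoration $(\bB,\ p,\ \alpha\wedge p^*\nu)$ on $W$. Similarly, $\fn$ corresponds to the decoration with trivial group, $q=p$ and $\eta=da$. The algebra $\fh$ corresponds to the decoration on $\hat W$ with $q=(p,a)$, where $V/\Lambda'$ is embedded in a Euclidean space.

\begin{lem}\label{lem:complete}
Every $Y\in\fl$ is complete on $\hat M$.
\end{lem}

\begin{proof}
On each fibre of $\hat W$, the proper map $a$ sends $Y$ to the complete affine vector field \eqref{eq:affine}. So $Y$ is complete on $\hat M^0$.

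For the remaining points we use the continuity principle for K\"ahler manifolds, compare \cite{Ivashkovich}. Any point of $\hat M$ lies on a closed holomorphic disc $\mathbb D$ whose boundary is in $\hat M^0$. Suppose that the flow $\varphi_t$ is defined on $\mathbb D$ for $0\le t<t_0<\infty$. The circles $\varphi_t(\partial\mathbb D)$ form a smooth family on the closed interval $[0,t_0]$. Since the K\"ahler form is closed, Stokes' theorem shows that the holomorphic discs $\varphi_t(\mathbb D)$ have bounded area. The manifold $\hat M$ has bounded geometry. By the monotonicity formula, the discs therefore stay at bounded distance from their boundaries. So they remain in a compact set, and the flow extends beyond $t_0$.
\end{proof}

Let $L_0$, $N_0$ and $H$ be the connected groups of transformations of $\hat M$ generated by $\fl$, $\fn$ and $\fh$. Put
$$L=\Lambda L_0,\qquad N=\Lambda N_0.$$
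Each of $L$, $N$, $H$ is an open subgroup of the group of c-projective transformations of $\hat M$ which preserve $\hat W$ and are symmetries of the corresponding decoration. Hence they are closed Lie groups. By Lemma~\ref{lem:gromov}, their stabilizers at points of $\hat M^0$ have finite index in real algebraic groups. They are normalized by $\Pi$.

Every $g\in L$ satisfies $a\circ g=B(g)a+\tau_g\circ p$, where $B(g)\in\bB$ acts trivially on $V/U$. Thus conjugation by $g$ sends transformations which translate $a$ by a constant to transformations of the same kind. It follows that $L$ normalizes $N_0$ and, as $L_0$ is connected, that $[L_0,\Lambda]\subset N_0$. So $N$ is normal in $L$, and $L/N$ is connected.

\begin{prop}\label{prop:lift}
After replacing $\Gamma$ by a subgroup of finite index, every $f\in\Gamma$ has a lift to $\hat M$ which belongs to $L_0$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:gromov} to the decoration defining $\fl$ and to $Z=X$. We may assume that $\Gamma$ preserves the orbit of a point $b\in\cP$. Then $b$ is joined to $f(b)$ by a chain of flow lines of infinitesimal symmetries. Lifting the chain to $\hat W$, we obtain $g\in L_0$ and a lift of $f$ which agree at one point of the Cartan bundle. Hence they coincide.
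\end{proof}

\section{The group $N$ is compact modulo $\Lambda$}\label{sec:translations}

\subsection{The action on the Albanese fibres.}
A connected component $F$ of a level set of $(p,a)$ is called \emph{regular} if at all its points $\alpha$ has the maximal rank attained on $M^0$. The points of such an $F$ are also called regular. By generic smoothness of the Albanese map, the regular points form an open dense $L$-invariant subset of $\hat M$. A regular $F$ is a compact complex submanifold with $TF=\ker\alpha$, and it projects isomorphically to $M$. A neighborhood of $F$ is holomorphically fibred by regular components.

\begin{lem}\label{lem:fibre}
Let $F$ be regular and $x\in F$. The split one-parameter subgroups of $L_x$ fix $F$ pointwise. The stabilizer $L_F$ of $F$ acts on $F$ through a compact group. The orbit $Lx$ is compact modulo $\Lambda$.
\end{lem}

\begin{proof}
By \eqref{eq:affine}, $\alpha(Y)$ is constant along $F$ for $Y\in\fl$. So a field of $\fl$ which vanishes at $x$ is tangent to $F$, and the first claim follows from Proposition~\ref{prop:split}.

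Let $X$ be the fibre of $p$ containing the image of $F$. By \eqref{eq:affine} and \eqref{eq:U}, the subspace $\alpha(\fl(y))\subset V$ is the same for all $y$ over $X$. So the Albanese map sends every $\fl$-orbit in $X$ onto a coset of one connected subgroup of the Albanese torus. By Lemma~\ref{lem:gromov} some orbit is compact, so this subgroup is closed. The preimage in $X$ of a coset is compact, and the flows of $\fl$ make it a fibre bundle over the coset. Hence the union $Z\subset X$ of the orbits which meet the image of $F$ is compact, being a component of such a preimage.

By Lemma~\ref{lem:gromov}, $Z$ contains a compact orbit. So there is $o\in F$ such that $Lo$ is closed in $\hat M$. Then $L_F/L_o\cong Lo\cap F$ is compact. By the first claim and (F1), $L_o$ acts on $F$ through a compact group, and hence so does $L_F$. Finally, the image of $Lx$ is a subbundle of $Z$ with compact fibres.
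\end{proof}

\begin{lem}\label{lem:zeros}
Every $Y\in\fh$ has a zero on every regular $F$.
\end{lem}

\begin{proof}
A holomorphic vector field on the compact K\"ahler manifold $F$ has a zero if and only if all holomorphic $1$-forms of $F$ annihilate it \cite{Fujiki,Lieberman}. So the fields in $\fh$ with a zero on $F$ form a subspace, which contains $[\fh,\fh]$.

By Lemma~\ref{lem:fibre}, restriction to finitely many regular components embeds $\fh$ into the Lie algebra of a compact group. Therefore $H$ has a unique maximal compact subgroup. Its Lie algebra is $\ft\oplus[\fh,\fh]$, where $\ft$ is the Lie algebra of a central torus normalized by $\Lambda$. By Lemma~\ref{lem:gromov}, some orbit $Ho\subset F$ is compact. By (F2),
$$\fh=\ft+[\fh,\fh]+\fh_o.$$
So it suffices to treat $Y\in\ft$. In other words, we must show that the map $\ft\to H_1(F,\R)$ induced on homology by the orbits of the torus is zero.

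The regular components in the fibre $X$ containing $F$ form a smooth family. Its base is a Zariski open subset of the Stein factorization of the Albanese map of $X$. The groups $H_1(F,\R)$ form a variation of Hodge structure on this base, polarized by the K\"ahler class. We use two theorems of Deligne. First, such a local system is semisimple, and its irreducible complex summands underlie polarized complex variations of Hodge structure \cite[1.11--1.13]{Deligne87}. In particular, summands of rank one are unitary. Second, every monodromy invariant class in $H^1(F,\R)$ is the restriction of a class on $X$; see \cite[4.1.1]{Deligne71}, and \cite{Fujiki80} for mixed Hodge theory in the K\"ahler case.

The image $\mathbb T$ of $\ft$ is a local subsystem. It is spanned by a lattice, and its monodromy is a quotient of the action of the abelian group $\Lambda$ on $\ft\subset\fk$. By the first theorem this monodromy is unitary, and hence finite. By neatness it is trivial. If $\mathbb T\ne0$, then by semisimplicity some invariant class in $H^1(F,\R)$ is nonzero on $\mathbb T$. By the second theorem this class comes from $X$. But all classes in $H^1(X,\R)$ vanish on $F$, since $F$ lies in a fibre of the Albanese map. So $\mathbb T=0$.
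\end{proof}

\begin{lem}\label{lem:unique}
If $Y\in\fh$ vanishes on one regular $F$, then $Y=0$.
\end{lem}

\begin{proof}
Let $y$ be a zero of $Y$ on a regular component $F'$. The linearization $dY_y$ is complex linear and takes values in $T_yF'$. By Lemma~\ref{lem:fibre}, its restriction to $T_yF'$ is semisimple with imaginary eigenvalues. So the coefficients of the characteristic polynomial of $i\,dY_y$ are real. They are also holomorphic functions on the zero set of $Y$, and hence locally constant. Along $F$ the linearization is nilpotent. So it is nilpotent at all zeros near $F$.

By Lemma~\ref{lem:zeros}, every $F'$ near $F$ contains a zero $y$. On $T_yF'$ the linearization is both semisimple and nilpotent, so it vanishes. The flow of $Y$ on $F'$ preserves a Riemannian metric, and therefore $Y|_{F'}=0$. Thus $Y$ vanishes on an open set.
\end{proof}

\subsection{Cocompactness.}

\begin{prop}\label{prop:cocompact}
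The quotient $\Lambda\backslash N$ is compact.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:fibre}, the $\fl$-orbit in $W$ of a regular point is compact. It is a union of $\fn$-orbits, so by Lemma~\ref{lem:gromov} it contains a compact one. Thus there is a regular point $x$ for which $\Lambda\backslash N/N_x$ is compact.

It remains to show that $N_x$ is compact. Let $Y$ generate a split one-parameter subgroup of $N_x$. The section $\alpha(Y)$ is locally constant and vanishes at $x$, so $Y\in\fh$. By Lemma~\ref{lem:fibre}, $Y$ vanishes on the regular component through $x$. By Lemma~\ref{lem:unique}, $Y=0$. Now (F1) shows that $N_x$ is compact.
\end{proof}

\section{Final step in the proofs of Theorems~\ref{thm:main} and~\ref{thm:structure}}\label{sec:final}

\begin{lem}\label{lem:isotropy}
Let $x$ be regular and $h\in L_x$. Then $\det dh_x=1$, and all eigenvalues of $dh_x$ on $T_x\hat M/\fn(x)$ have absolute value one.
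\end{lem}

\begin{proof}
The map $dh_x$ preserves the filtration $T_xF\subset\ker dp\subset T_x\hat M$. On $T_xF$ it belongs to a compact group, by Lemma~\ref{lem:fibre}. On $T_x\hat M/\ker dp$ it is the identity. The form $\alpha$ identifies the middle quotient with a subspace of $V$, on which $dh_x$ acts as $B(h)$. By \eqref{eq:U}, this subspace contains $\alpha(\fn)\supset U$. Both claims follow, since $B(h)$ is the identity on $V/U$ and $\det B(h)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lift a volume form $\mu$ from $M$ to $\hat M$. By Proposition~\ref{prop:cocompact}, $\Lambda\backslash N$ has a unique $N$-invariant probability measure. The volume form
$$\mu_0=\int_{\Lambda\backslash N}g^*\mu\;dg$$
is smooth and $N$-invariant. It is also $\Pi$-invariant, since $\Pi$ normalizes $\Lambda$ and $N$.

The connected group $Q=L/N$ acts on $N$-invariant tensor fields. For a maximal compact subgroup $C\subset Q$, with preimage $\tilde C\subset L$, put
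$$\mu_C=\int_Cc^*\mu_0\;dc.$$
This is a smooth $\tilde C$-invariant volume form on $\hat M$.

We first show that $\mu_C$ is $L$-invariant. Let $x$ be regular. By Proposition~\ref{prop:cocompact} the orbit $Nx$ is closed, so its stabilizer $NL_x$ is a closed subgroup. The group $Q_x=NL_x/N$ has finitely many components, and $Q/Q_x$ is compact by Lemma~\ref{lem:fibre}. By (F2), $C$ is transitive on $Q/Q_x$. That is,
\begin{equation}\label{eq:product}
L=\tilde C\,L_x.
\end{equation}
Write $g\in L$ as $g=ch$ with $c\in\tilde C$ and $h\in L_x$. Then $g^*\mu_C=h^*\mu_C$, and by Lemma~\ref{lem:isotropy} this agrees with $\mu_C$ at $x$. Regular points are dense, so $g^*\mu_C=\mu_C$.

Next we show that $\mu_C$ does not depend on $C$. Write $\mu_0=v\,\mu_C$ with an $N$-invariant function $v$. For any maximal compact subgroup $C'$ we have
$$\mu_{C'}(x)=\Big(\int_{C'}v(cx)\,dc\Big)\,\mu_C(x).$$
Let $x$ be regular. The tangent space of $Q/Q_x$ at the base point is $\fl(x)/\fn(x)$. By Lemma~\ref{lem:isotropy}, $Q/Q_x$ carries a $Q$-invariant probability measure. Since $C'$ is transitive, the integral above is the integral of $v$ with respect to this measure. So it is independent of $C'$, and $\mu_{C'}=\mu_C$.

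For $\gamma\in\Pi$ we now have $\gamma^*\mu_C=\mu_{\gamma^{-1}C\gamma}=\mu_C$. So $\mu_C$ descends to $M$, and by Proposition~\ref{prop:lift} it is $\Gamma$-invariant. As explained at the beginning of Section~\ref{sec:group}, we obtain a volume form on the original manifold which is invariant under its whole c-projective group.

Finally, under the change \eqref{eq:change} the trace of the connection changes by $2(n+1)\Phi$. So exactly one connection in $[\nabla]$ makes this volume form parallel. This connection is invariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
We take the cover, the group and the fibration from Propositions~\ref{prop:fibration} and~\ref{prop:lift}. This gives (1). For $f\in\Gamma$ the map $f_*$ lies in $B(L_0)$, so $(f_*-\Id)V\subset U$. Now (2) follows from \eqref{eq:U}.

For (3), average a Riemannian metric in the same way as $\mu$. We obtain a $\tilde C$-invariant metric on $\hat M$. It is $\Lambda$-invariant, so its restriction to a component of the preimage of $X$ descends to $X$. Let $x\in F$ be regular. By \eqref{eq:product}, $L_x$ is transitive on $L/\tilde C=Q/C$. Every compact subgroup of $L_x$ has a fixed point in $Q/C$. So some maximal compact subgroup of $L_x$ is contained in $\tilde C$. By (F1), Lemma~\ref{lem:fibre} and \eqref{eq:product}, every element of $L$ agrees on $F$ with an element of $\tilde C$. Hence it is isometric on $F$.

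If $A$ is a point, then $V=0$. So $\Lambda$ is trivial and $L=N$, which is compact by Proposition~\ref{prop:cocompact}. Now (4) follows from Proposition~\ref{prop:lift}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
If there is a Zariski dense orbit, then $S$ is a point and $X=M'$. By Theorem~\ref{thm:structure}(2), the image of the Albanese map and its set of critical values are invariant under $A_1$. The group $\Gamma$ acts on $A/A_1$ by translations. The image of $M'$ in $A/A_1$ is the Zariski closure of an orbit, and hence a translate of a subtorus. It generates $A/A_1$, so it is everything. Thus the Albanese map is surjective, and $A/A_1$ has no nonempty proper $\Gamma$-invariant subvariety. So there are no critical values. By continuity, Theorem~\ref{thm:structure}(3) holds on all fibres.

Suppose now that $\CProj(M)$ contains an Anosov diffeomorphism. Some power of it lifts to an element $f\in\Gamma$. The $f$-orbit of a regular point stays in a compact set of regular points, by Lemma~\ref{lem:fibre}. Along it, $f$ acts isometrically on $TF$, and trivially on $TM'/\ker dp$ and on $\alpha(\ker dp)/U$. By hyperbolicity these three bundles are zero. So $X=M'$ and $\dim_\R U=2n$. By \eqref{eq:U}, $\alpha$ maps every tangent space of $M'$ isomorphically onto $U$. Hence the Albanese map is a covering of a torus, and $M'$ is a torus.
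\end{proof}

\end{document}
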